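\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\spt}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\begin{document}

\title[Regularity for concave costs]{Sharp regularity of optimal transport maps for concave costs where the supports meet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the cost $|x-y|^\alpha$, $0<\alpha<1$, the optimal plan between two densities $f$ and $g$ keeps their common mass fixed and moves the rest by a map. We prove that this map is regular at the interface between $\{f>g\}$ and $\{f<g\}$, where the cost is singular. If $f-g$ is smooth and vanishes transversally, the map is a $C^{1,1-\alpha}$ diffeomorphism between two one-sided neighborhoods of the interface, tangent to the mirror reflection. The exponent is optimal. The result extends to jumps and to any order of vanishing. It requires no convexity and no smallness, it holds although the Ma--Trudinger--Wang condition fails, and the estimates do not depend on the measures away from the point considered.
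\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ and $\nu$ be compactly supported positive measures on $\R^d$, $d\ge2$, with the same finite mass. The Monge--Kantorovich problem for a cost depending on the distance is
$$(K)\qquad \min\left\{\int \ell(|x-y|)\,d\gamma\;:\;\gamma\text{ has marginals }\mu\text{ and }\nu\right\}.$$
One first asks whether the optimal plan comes from a map, and then whether this map is regular. For $\ell(r)=r^2$ the answers are the theorems of Brenier \cite{Bre} and Caffarelli \cite{Caf1,Caf2}.

Strictly concave increasing functions $\ell$, such as $\ell(r)=r^\alpha$ with $0<\alpha<1$, model economies of scale. For them the first question was answered by Gangbo and McCann \cite{GM} and, in general form, by Pegon, Piazzoli and Santambrogio \cite{PPS}. Put $\sigma=\mu-\nu$. The common part of $\mu$ and $\nu$ does not move and, if $\sigma_+$ does not charge $(d-1)$-rectifiable sets, a unique optimal map $T$ carries $\sigma_+$ to $\sigma_-$.

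The difficulty in these works is that the supports of $\sigma_+$ and $\sigma_-$ may touch, so that the singularity of the cost on the diagonal cannot be avoided. This is the usual situation: for two continuous densities the supports meet wherever $f-g$ changes sign. On the line, McCann \cite{McC} described the solution through a no-crossing rule (see \cite{Kan} for a recent development). In higher dimension, as far as we know, even the continuity of $T$ at such an interface was not known.

The available regularity results are of two kinds. Those of the first kind need convexity assumptions on the domains and the condition of Ma, Trudinger and Wang \cite{MTW}; see \cite{CFT,HW,JS} for recent results at the boundary. That condition is necessary for a general continuity theorem \cite{Loe}, and it fails for our costs (Section \ref{sec:mtw}). Those of the second kind hold for general smooth costs, and give regularity where the map is already known to be close to an affine one \cite{CF,DF,OPR}. They imply smoothness outside a closed null set (whose dimension is estimated in \cite{CLLLW} for the quadratic cost), but they do not locate that set. They also need the cost to be smooth: for instance, the result of \cite{GK} on convex powers stays away from fixed points. Here the interface is a null set, the cost is not even Lipschitz there, and the densities may vanish on it.

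We show that the interface is nevertheless always a regular part of the problem. Our only assumption is local. In some open set $\Omega$, the measure $\sigma$ has the density
\begin{equation}\label{H}\tag{H}
\sigma=a\,\tau^m\ \text{ on }\{\tau>0\},\qquad \sigma=-b\,|\tau|^m\ \text{ on }\{\tau<0\},
\end{equation}
where $m\ge0$ is a real number, $a$ and $b$ are positive functions, and $\nabla\tau\ne0$ on $\Sigma=\{\tau=0\}$. Two densities with $\nabla f\neq\nabla g$ on $\{f=g\}$ correspond to $m=1$, $a=b=1$, $\tau=f-g$. Two bodies in contact along a hypersurface correspond to $m=0$. On $\Sigma$ we set
$$n=\nabla\tau/|\nabla\tau|,\qquad \lambda=(a/b)^{1/(m+1)}.$$

Section 2 collects the tools. Section 3 contains the main step: we blow up the problem at $\Sigma$ and prove that the only possible limit is the map $(x',x_d)\mapsto(x',-\lambda x_d)$. For this we compare the Kantorovich potential with its translates, in the spirit of the sliding method \cite{BN} and of the doubling of variables \cite{IL}. The potential has no regularity to start with, but we show that it has a second order expansion at the contact points. The equation then contradicts the concavity of the cost. This part needs only $C^1$ data.

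Section 4 deals with smooth data. The $\ve$-regularity theory of \cite{DF,OPR} now applies in every ball whose radius is a small multiple of its distance from $\Sigma$. Barriers for the linearized equation, which degenerates on $\Sigma$, then give the sharp estimate. The outcome is the following statement, in which $u$ is a Kantorovich potential as in \eqref{lip}.

\begin{mainthm}
Let $\ell(r)=r^\alpha$ with $0<\alpha<1$, and assume \eqref{H} with $\tau,a,b\in C^\infty(\Omega)$. Every $p\in\Sigma$ is the center of a ball $B$ with the following properties.
\begin{itemize}
\item[(a)] There are maps $T$ on $B\cap\{\tau\ge0\}$ and $S$ on $B\cap\{\tau\le0\}$ such that, in every optimal plan, the mass leaving $x$ goes to $T(x)$ and the mass arriving at $y$ comes from $S(y)$. They are $C^\infty$ off $\Sigma$ and $C^{1,1-\alpha}$ up to $\Sigma$. They fix $\Sigma$ pointwise and are inverse to each other near $p$.
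\item[(b)] For some $\theta>0$ the restriction of $u$ to $\Sigma\cap B$ is $C^{1,\theta}$ and, for $\bar x\in\Sigma\cap B$ and small $t>0$,
$$T(\bar x+tn)=\bar x-\lambda t\,n-\frac{((1+\lambda)t)^{2-\alpha}}{\alpha}\,\nabla_\Sigma u(\bar x)+O(t^{2-\alpha+\theta}),$$
where $n$ and $\lambda$ are evaluated at $\bar x$.
\end{itemize}
The ball, $\theta$ and all the bounds depend only on $\alpha$, $p$ and the restriction of $\sigma$ to $\Omega$. For every $d$, $\alpha$ and $m$ the exponent $1-\alpha$ is optimal.
\end{mainthm}

Thus no distribution of mass outside $\Omega$, however large or singular, can prevent a layer of definite thickness from being folded across $\Sigma$. The rest of the problem is first seen at the order $t^{2-\alpha}$. Farther from $\Sigma$ the map may well be discontinuous, as it must be when $\{f>g\}$ is connected and $\{f<g\}$ consists of two distant pieces. Corollary \ref{global} describes the resulting global picture.

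An appendix proves the optimality of the exponent and computes the sign of the Ma--Trudinger--Wang tensor.

\section{Tools}

\subsection{Optimal plans for concave costs}

Let $\ell$ be continuous, increasing and strictly concave, with $\ell(0)=0$. Then $\ell(|x-y|)$ is a distance. By Kantorovich--Rubinstein duality \cite{Vil} there is a function $u$ on $\R^d$ such that
\begin{equation}\label{lip}
u(x)-u(y)\le\ell(|x-y|)\qquad\text{for all }x,y,
\end{equation}
with equality on the support of every optimal plan. The part $\gamma_O$ of an optimal plan which lies off the diagonal has marginals $\sigma_+$ and $\sigma_-$ (\cite{GM}, \cite[Theorem 2.3]{PPS}). It is concentrated on the compact set
$$\Gamma=\{(x,y)\in\spt\sigma_+\times\spt\sigma_-:\ u(x)-u(y)=\ell(|x-y|)\}.$$
If $(x,y)\in\Gamma$ we call $x$ and $y$ \emph{partners}. We write $\Gamma(K)$ for the set of the $y$ with a partner $x\in K$, and $\Gamma^{-1}(K)$ for the set of the $x$ with a partner $y\in K$. Every point of $\spt\sigma_\pm$ has a partner and, for compact $K$,
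\begin{equation}\label{hall}
\sigma_+(K)\le\sigma_-(\Gamma(K)),\qquad \sigma_-(K)\le\sigma_+(\Gamma^{-1}(K)).
\end{equation}

\begin{lemma}\label{long}
Let $u$ satisfy \eqref{lip}, with equality at a pair $(x,y)$ such that $|x-y|\ge R>0$.
\begin{itemize}
\item[(i)] For every $w$ we have $u(w)\le u(x)+\frac{\ell(R)}R|w-x|$ and $u(w)\ge u(y)-\frac{\ell(R)}R|w-y|$.
\item[(ii)] If equality also holds at $(\tilde x,\tilde y)$, with $|\tilde x-\tilde y|\ge R$ and $|x-\tilde y|\le D$, then $2\ell(R)-\ell(2R+D)\le\ell(D)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $u(w)-u(x)\le\ell(|w-y|)-\ell(|x-y|)$, and the slope of $\ell$ on $[R,\infty)$ is at most $\ell(R)/R$. This gives the first inequality in (i), and the second is symmetric. For (ii), let $\rho$ and $\tilde\rho$ be the two lengths. Then
$$\ell(\rho)+\ell(\tilde\rho)=u(x)-u(\tilde y)+u(\tilde x)-u(y)\le\ell(D)+\ell(\rho+\tilde\rho+D),$$
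and by concavity $\ell(\rho)+\ell(\tilde\rho)-\ell(\rho+\tilde\rho+D)$ is nondecreasing in $\rho$ and in $\tilde\rho$.
\end{proof}

Throughout the paper $c(z)=|z|^\alpha$. Its gradient is injective on $\R^d\setminus\{0\}$, and its Hessian
$$A(z)=\alpha|z|^{\alpha-2}\Big(I-(2-\alpha)\frac{z\otimes z}{|z|^2}\Big)$$
is invertible, with $A(z)z\cdot z<0$. For $z\ne0$ we will use the function
\begin{equation}\label{Phi}
\Phi_z(\xi,\eta)=c(z+\xi)+c(z-\eta)-c(z+\xi-\eta)-c(z).
\end{equation}
It is smooth near the origin, it vanishes if $\xi=0$ or $\eta=0$, and its quadratic part is $A(z)\xi\cdot\eta$.

\subsection{Two results on the Monge--Amp\`ere equation}

The first is the theorem of J\"orgens, Calabi and Pogorelov, for Alexandrov solutions (see \cite[Chapter 4]{Fig}).

\begin{thm}\label{JCP}
Let $U:\R^d\to\R$ be convex and let $\Lambda>0$. If $|\partial U(K)|=\Lambda|K|$ for every compact set $K$, then $U$ is a quadratic polynomial.
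\end{thm}

The second is the $\ve$-regularity theorem of De Philippis and Figalli \cite[Theorems 4.3 and 5.3]{DF}. See also \cite[Theorem 1.1]{OPR}, where the bound is explicit. We need only the case in which all displacements are known to be small.

\begin{thm}\label{eps}
There are $\delta_0,\rho_0,C_0>0$, depending only on $d$, with the following property. Let $F$ be a closed set with $B_{1/2}\subset F\subset B_2$, and let $\gamma$ be optimal for a cost $\tilde c$ between $f_0\mathbf 1_F$ and $f_1\mathbf 1_{\overline B_1}$. Suppose that $|\xi-\eta|\le\delta_0$ on $\spt\gamma$ and that
$$\|\tilde c+\xi\cdot\eta\|_{C^3(B_3\times B_3)}+\|f_0-1\|_{C^1(B_3)}+\|f_1-1\|_{C^1(B_3)}\le\delta_0.$$
Then on $B_{\rho_0}$ the plan $\gamma$ is induced by a map whose $C^{1,1/2}$ norm is at most $C_0$.
\end{thm}

We also use the interior Schauder estimates and the Harnack inequality \cite{GT}.

\section{The $C^1$ case: the map is tangent to a reflection}

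In this section we assume \eqref{H} with $\tau\in C^1$ and $a,b$ continuous. The cost is as in Section 2.1 and behaves like a power at the origin:
$$\lim_{r\to0}\ell(rs)/\ell(r)=s^\alpha\quad\text{for all }s>0,\qquad 0<\alpha<1.$$
We regard $\ell$ and the restriction of $\sigma$ to $\Omega$ as fixed. Any problem with these data, together with a potential $u$ for it, is called \emph{admissible}.

\begin{thm}\label{first}
For $p\in\Sigma$ and $\ve>0$ there is $r>0$ such that, in every admissible problem, every $(x,y)\in\Gamma$ with $x\in B_r(p)$ or $y\in B_r(p)$ satisfies
$$\big|x-y-(1+\lambda(p))\dist(x,\Sigma)\,n(p)\big|\le\ve\dist(x,\Sigma).$$
\end{thm}

\subsection{Blow-ups}

Fix $p\in\Sigma$. After a rotation and a multiplication of $\tau$ by a constant, which does not change $\lambda$, we may assume $\nabla\tau(p)=e_d$.

Take a sequence of admissible problems with potentials $u^k$, points $p_k\in\Sigma$ tending to $p$, and radii $r_k\to0$. Set
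$$u_k(x)=\frac{u^k(p_k+r_kx)-u^k(p_k)}{\ell(r_k)},\qquad \ell_k(s)=\frac{\ell(r_ks)}{\ell(r_k)}.$$
Let $\Gamma_k$ and $\sigma_k$ be the images of $\Gamma$ and of $r_k^{-d-m}\sigma$ in the new variables. On every ball, the densities of $(\sigma_k)_\pm$ converge in $L^1$ to
$$f_+=a(p)\,x_d^m\,\mathbf 1_{\{x_d>0\}},\qquad f_-=b(p)\,|x_d|^m\,\mathbf 1_{\{x_d<0\}}.$$
The monotone functions $\ell_k$ converge locally uniformly. Hence a subsequence of $u_k$ converges locally uniformly to a function $v$ with $v(x)-v(y)\le c(x-y)$. We call $v$ a \emph{blow-up} at $p$. Every limit of pairs of $\Gamma_k$ belongs to the closed set
$$G=\{(x,y):\ x_d\ge0\ge y_d,\ v(x)-v(y)=c(x-y)\}.$$
Replacing $v$ by $-v(-\,\cdot)$ exchanges the roles of the two half-spaces. This is what ``by symmetry'' means below.

A priori some mass could be sent to infinity in the limit. The next lemma says where this cannot happen.

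\begin{lemma}\label{limit}
Let $K$ be compact. If the sets $\Gamma_k(K)$ are uniformly bounded, then
\begin{equation}\label{hall2}
\int_Kf_+\le\int_{G(K)}f_-.
\end{equation}
They are uniformly bounded if $K\subset\{v<\sup v\}$, and then $G(K)$ is bounded too. The symmetric statements hold for $\Gamma_k^{-1}$, $G^{-1}$ and $\{v>\inf v\}$.
\end{lemma}

\begin{proof}
If $\Gamma_k(K)\subset\overline B_R$, then every neighborhood of the compact set $G(K)\cap\overline B_R$ contains $\Gamma_k(K)$ for large $k$. So \eqref{hall} passes to the limit.

If $K\subset\{v<\sup v\}$, choose $w$ with $v(w)>\max_Kv$, and then $R$ such that $R^{\alpha-1}|w-x|<v(w)-v(x)$ on $K$. By Lemma \ref{long}(i), the pairs of $G$ starting in $K$ have length less than $R$. So do those of $\Gamma_k$ for large $k$.
\end{proof}

In particular, if $x_d>0$ and $v(x)<\sup v$, then $G$ is bounded near $x$, and \eqref{hall2} for small balls shows that $G(x)\ne\emptyset$.

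\subsection{Second order expansions at contact points}

We call $x$ a \emph{good source} if $x_d>0$, $v(x)<\sup v$, and a smooth function touches $v$ locally from below at $x$. We call $y$ a \emph{good sink} if $y_d<0$, $v(y)>\inf v$, and a smooth function touches $v$ locally from above at $y$.

\begin{lemma}\label{good}
A good source or a good sink belongs to exactly one pair $(x,y)\in G$, and $x_d>0>y_d$. Put $z=x-y$, $q=\nabla c(z)$ and $A=A(z)$. Then $v$ has gradient $q$ at the good point. Every sequence $\ve\to0$ has a subsequence along which, for all $\xi,\eta\in\R^d$,
\begin{align*}
v(x+\ve\xi)&=v(x)+\ve\,q\cdot\xi+\tfrac{\ve^2}2(A-M)\xi\cdot\xi+o(\ve^2),\\
v(y+\ve\eta)&=v(y)+\ve\,q\cdot\eta+\tfrac{\ve^2}2(AM^{-1}A-A)\eta\cdot\eta+o(\ve^2),
\end{align*}
where $M$ is symmetric, positive definite, and $\det M=|\det A|\,f_+(x)/f_-(y)$.
\end{lemma}

\begin{proof}
The conclusion is invariant under the symmetry, which replaces $M$ by $AM^{-1}A$. So let $x$ be a good source, and let $y\in G(x)$. The function $v(y)+c(\cdot-y)$ touches $v$ from above at $x$. Hence $v$ is differentiable at $x$ with gradient $\nabla c(x-y)$, and this determines $y$. Define
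$$U(\xi)=c(z+\xi)-v(x+\xi)+v(y),\qquad V(\eta)=c(z-\eta)+v(y+\eta)-v(x).$$
Both are nonnegative, and $U(\xi)\le C|\xi|^2$ near $0$. With $\Phi=\Phi_z$ as in \eqref{Phi},
\begin{equation}\label{UV}
U(\xi)+V(\eta)\ge\Phi(\xi,\eta).
\end{equation}
Equality holds if $(x+\xi,y+\eta)\in G$, and we then say that $\xi$ and $\eta$ are \emph{paired}. Every small $\xi$ is paired with some $\eta$, and all such $\eta$ tend to $0$ with $\xi$.

\smallskip
\emph{Step 1: a convex limit.} For paired $\xi,\eta$ and all $\xi'$,
\begin{equation}\label{support}
U(\xi')\ge U(\xi)+\Phi(\xi',\eta)-\Phi(\xi,\eta).
\end{equation}
Moreover $\nabla_\xi\Phi=A\eta+O(|\eta|(|\xi|+|\eta|))$. Taking $\xi'=\xi+|\xi|A\eta/|A\eta|$, we find $|\eta|\le C|\xi|$ for small $\xi$. By \eqref{support} the functions $U_\ve=\ve^{-2}U(\ve\,\cdot)$ are then locally equi-Lipschitz. Along a subsequence they converge to some $U_0$, with $0\le U_0\le C|\xi|^2$.

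If $\ve\xi_\ve$ and $\ve\eta_\ve$ are paired and $(\xi_\ve,\eta_\ve)\to(\xi,\eta)$, then \eqref{support} gives
\begin{equation}\label{subdiff}
A\eta\in\partial U_0(\xi).
\end{equation}
Every $\xi$ occurs in such a limit, so $U_0$ is convex. Applying \eqref{hall2} to $x+\ve K$ we obtain
$$f_+(x)|K|\le b(p)|y_d|^m\,|A^{-1}\partial U_0(K)|$$
for every compact $K$, with the convention $0^0=1$. Thus $|y_d|^m>0$ and
\begin{equation}\label{sub}
|\partial U_0(K)|\ge\Lambda|K|,\qquad \Lambda=\frac{|\det A|\,f_+(x)}{b(p)|y_d|^m}.
\end{equation}

\emph{Step 2: quadratic growth.} Suppose that $U_0\le1$ on an ellipsoid $\mathcal E$. On the concentric ellipsoid of half the size, the subgradients of $U_0$ lie in an ellipsoid of volume $C/|\mathcal E|$. By \eqref{sub}, $|\mathcal E|\le C$. The convex set $\{U_0\le1\}$ contains a fixed ball, so it is contained in a fixed ball. As this holds for every subsequential limit, we get
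\begin{equation}\label{growth}
U(\xi)\ge|\xi|^2/C\quad\text{near }0.
\end{equation}

\emph{Step 3: the partners surround $y$.} Let $w\ne0$ and $\xi=A^{-1}w$. Let $\ve\eta_\ve$ be paired with $\ve\xi$, and let $\eta$ be a limit point of $\eta_\ve$. By \eqref{subdiff} and \eqref{growth}, $w\cdot\eta\ge U_0(\xi)>0$. Equality in \eqref{UV} gives $V(\ve\eta_\ve)=O(\ve^2)$, so that
$$v(y+\ve\eta_\ve)=v(y)+\ve\,q\cdot\eta_\ve+O(\ve^2).$$
We make three choices of $w$. Since $y+\ve\eta_\ve$ lies in the closed lower half-space, $w=e_d$ gives $y_d<0$. The choice $w=-q$ gives $v(y)>\inf v$. Finally, let $\tilde x\in G^{-1}(y)$ and $\tilde q=\nabla c(\tilde x-y)$. From $v\ge v(\tilde x)-c(\tilde x-\cdot)$, with equality at $y$, we get $(\tilde q-q)\cdot\eta\le0$. If $\tilde q\neq q$, the choice $w=\tilde q-q$ contradicts this. Hence $G^{-1}(y)=\{x\}$.

\smallskip
\emph{Step 4: the equation.} By Step 3 and Lemma \ref{limit}, every small $\eta$ is paired with some $\xi$, and all such $\xi$ tend to $0$ with $\eta$. For these pairs $U(\xi)\le\Phi(\xi,\eta)\le C|\xi||\eta|$, so $|\xi|\le C|\eta|$ by \eqref{growth}. It follows from \eqref{UV} that $\ve^{-2}V(\ve\eta)\to U_0^*(A\eta)$, where $U_0^*$ is the Legendre transform. The symmetric form of \eqref{hall2}, together with \eqref{subdiff}, gives
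$$|K'|\le\Lambda\,|\partial U_0^*(K')|\qquad\text{for compact }K'.$$
Apply this to compact sets $K'\subset\partial U_0(K)$ on which $U_0^*$ is differentiable. They satisfy $\partial U_0^*(K')\subset K$ and exhaust $\partial U_0(K)$ in measure. So equality holds in \eqref{sub}. By Theorem \ref{JCP}, $U_0=\frac12M\xi\cdot\xi$ with $\det M=\Lambda$, and $U_0^*(A\eta)=\frac12AM^{-1}A\eta\cdot\eta$. The expansions follow from the definitions of $U$ and $V$.
\end{proof}

\subsection{Classification of blow-ups}

\begin{prop}\label{slide}
Every blow-up at $p$ is a nondecreasing function of $x_d$ alone.
\end{prop}

\begin{proof}
Taking the supremum over all admissible problems, define
$$\kappa=\limsup_{\substack{x\to p,\ h\to0\\ h_d>0}}\ \sup_u\ \frac{u(x)-u(x+h)}{\ell(|h|)}\,\frac{h_d}{|h|}\ \le\ 1.$$
Every blow-up at $p$ satisfies
\begin{equation}\label{double}
v(x)-v(x+h)\le\kappa\,\omega(h)\quad\text{whenever }h_d>0,\qquad \omega(h)=|h|^{1+\alpha}/h_d.
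\end{equation}
If $\kappa\le0$, then by continuity $v(x+h)\ge v(x)$ whenever $h_d\ge0$, which is the claim. Suppose that $\kappa>0$.

\smallskip
\emph{Step 1: an extremal blow-up.} Take $u^k,x_k,h_k$ realizing the upper limit, and put $r_k=|h_k|$. We may assume $h_k/r_k\to h$, and necessarily $h_d\ge\kappa$.

Fix $R$ with $R^{\alpha-1}<\kappa$. For large $k$ the ball of center $x_k$ and radius $(R+1)r_k$ meets $\Sigma$. Otherwise $\tau$ would have constant sign in it. In the positive case $x_k+h_k$, and in the negative case $x_k$, would have a partner at distance at least $Rr_k$. Lemma \ref{long}(i) would give $u^k(x_k)-u^k(x_k+h_k)\le\ell(Rr_k)/R$, and so $\kappa\le R^{\alpha-1}$.

We can therefore blow up with radii $r_k$ at points of $\Sigma$ nearest to $x_k$. We obtain a blow-up $v$ and two points $x^0$ and $x^1=x^0+h$ with
$$v(x^0)-v(x^1)=\kappa\,\omega(h).$$

\emph{Step 2: two parallel pairs.} Either $x^1_d>0$ or $x^0_d<0$. The symmetry preserves \eqref{double}, so we may assume $x^1_d>0$. We have $v(x^1)<v(x^0)$, and $v(x^0)-\kappa\,\omega(\cdot-x^0)$ touches $v$ from below at $x^1$. So $x^1$ is a good source. Let $y^1=x^1-z$ be its partner, and put $y^0=y^1-h=x^0-z$. Then $y_d^0<y_d^1<0$ and
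$$\kappa\,\omega(h)\ge v(y^0)-v(y^1)\ge\big(v(x^0)-c(z)\big)-\big(v(x^1)-c(z)\big)=\kappa\,\omega(h).$$
Both inequalities are thus equalities. The first shows that $y^0$ is a good sink. The second shows that $v(x^0)-c(x^0-\cdot)$ touches $v$ from below at $y^0$, so that $\nabla v(y^0)=\nabla c(z)$. Hence the partner of $y^0$ is $x^0$, and Lemma \ref{good} applies to both pairs $(x^i,y^i)$, with the same $q$ and $A$. We take a common subsequence and call the matrices $M_0$ and $M_1$. Since $0<x^0_d<x^1_d$ and $y^0_d<y^1_d<0$,
\begin{equation}\label{dets}
\det M_0\le\det M_1.
\end{equation}

\emph{Step 3: contradiction.} By \eqref{double},
$$v(x^0+\ve\xi)-v(x^1+\ve\xi')\le\kappa\,\omega\big(h+\ve(\xi'-\xi)\big).$$
The terms of order zero and one cancel, because $q=-\kappa\nabla\omega(h)$. We are left with
\begin{equation}\label{matrix}
(A-M_0)\xi\cdot\xi-(A-M_1)\xi'\cdot\xi'\le C|\xi'-\xi|^2.
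\end{equation}
For $\xi'=\xi$ this says $M_1\le M_0$. By \eqref{dets}, the two positive definite matrices are equal. For $\xi'=\xi+s\zeta$, \eqref{matrix} now gives $-2s(A-M_0)\xi\cdot\zeta\le O(s^2)$ for both signs of $s$. Therefore $A=M_0$. This is impossible, since $Az\cdot z<0$.
\end{proof}

\begin{prop}\label{reflection}
For every blow-up at $p$, the set $G$ is the graph of
$$T_\infty(x',x_d)=(x',-\lambda(p)x_d),\qquad x_d\ge0.$$
Along a subsequence, both $\Gamma_k(K)$ and $\Gamma_k^{-1}(K)$ are uniformly bounded for each compact $K$.
\end{prop}

\begin{proof}
Suppose that, along a subsequence, $\Gamma_k$ contains pairs which start in a fixed compact set and whose lengths tend to infinity. For each $D$, the quantity $2R^\alpha-(2R+D)^\alpha$ tends to infinity with $R$. So Lemma \ref{long}(ii) shows that $\Gamma_k^{-1}(K)$ is uniformly bounded along this subsequence, for each compact $K$. Thus at least one of the two boundedness properties holds, and by symmetry we assume that it is the one for $\Gamma_k^{-1}$.

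Write $v(x)=\bar v(x_d)$. Since $v(x)-v(y)\le|x_d-y_d|^\alpha$, the set $G$ consists of the pairs $((x',t),(x',-s))$ with $(t,s)$ in
$$H=\{(t,s)\in[0,\infty)^2:\ \bar v(t)-\bar v(-s)=(t+s)^\alpha\}.$$
The symmetric form of \eqref{hall2}, for $K=[0,1]^{d-1}\times[-s,0]$ and $s\to\infty$, shows that $t$ is unbounded on $H$. If $(t,s)\in H$ and $0\le t'<t$, then $\bar v(t')\le\bar v(-s)+(t'+s)^\alpha<\bar v(t)$. Hence $v<\sup v$ everywhere, and Lemma \ref{limit} gives the other boundedness property.

If $(t,s)$ and $(t',s')$ belong to $H$, then
$$(t+s)^\alpha+(t'+s')^\alpha\le(t+s')^\alpha+(t'+s)^\alpha.$$
By strict concavity $(t-t')(s-s')\ge0$. So for $(t,s)\in H$ and $t'<t$, the partners of $[0,1]^{d-1}\times[0,t']$ lie in $[0,1]^{d-1}\times[-s,0]$. Then \eqref{hall2} yields $a(p)t^{m+1}\le b(p)s^{m+1}$. The opposite inequality is symmetric, and so $s=\lambda(p)t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
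Blowing up a fixed problem at a fixed point of $\Sigma$, we see from the boundedness in Proposition \ref{reflection} that this point has no partner but itself. So the inequality holds for pairs with an endpoint on $\Sigma$.

If the theorem were false, there would be a sequence of admissible problems and of pairs violating it, with one endpoint $w_k\notin\Sigma$ tending to $p$. Blow up at points of $\Sigma$ nearest to $w_k$, with $r_k=\dist(w_k,\Sigma)$. By Proposition \ref{reflection}, a subsequence of the rescaled pairs converges to $(e_d,-\lambda(p)e_d)$ or to $(e_d/\lambda(p),-e_d)$. In both cases the inequality holds for large $k$, a contradiction.
\end{proof}

\section{The smooth case: sharp estimates up to the interface}

From now on $\ell(r)=r^\alpha$ and the data in \eqref{H} are smooth. Near $p$ we replace $\tau$ by the signed distance $t$ from $\Sigma$, which multiplies $a$ and $b$ by the same smooth positive factor. We use normal coordinates $(x',t)$ and write $\partial_1,\dots,\partial_{d-1},\partial_t$ for the coordinate fields. We extend $n$ and $\lambda$ as functions of $x'$, so that $n=\nabla t$, and we keep $n(p)=e_d$. The densities of $\sigma_\pm$ are also denoted by $\sigma_\pm$.

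We work in $D=B\cap\{t>0\}$, where $B$ is a ball centered at $p$ which we will shrink finitely many times. We write
$$\varphi=O_*(t^\beta)\qquad\text{if}\qquad|\nabla^j\varphi|\le C_j\,t^{\beta-j}\ \text{ in }D\text{ for every }j\ge0.$$
All radii and constants are the same for all admissible problems.

\subsection{Estimates at the scale of the distance}

\begin{prop}\label{whitney}
If $B$ is small, $u$ is smooth in $D$ and each $x\in D$ has a single partner $T(x)$. The map $T$ is a local diffeomorphism, $x-T(x)=O_*(t)$, and
\begin{equation}\label{jac}
|\det DT|\,\sigma_-(T)=\sigma_+.
\end{equation}
With $A=A(x-T(x))$, the matrix $M=A-D^2u=A\,DT$ is positive definite, and
$$\nabla u=O_*(t^{\alpha-1}),\qquad N:=t^{\alpha-2}M^{-1}=O_*(1).$$
As $x\to p$ in $D$, we have $DT\to DT_\infty$, $t^{1-\alpha}\nabla u\to\alpha(1+\lambda(p))^{\alpha-1}e_d$, $t\nabla N\to0$, and $N$ tends to a positive definite matrix.
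\end{prop}

\begin{proof}
By Lemma \ref{long}(i), $u$ is locally Lipschitz in $\Omega\setminus\Sigma$. At a point of differentiability in this set, the gradient determines the partner. So almost every point of $\Omega$ has only one partner.

Take admissible problems and points $x_k\to p$ with $t(x_k)>0$. Blow up at their projections on $\Sigma$, with $r_k=t(x_k)$. The rescaled points tend to $e_d$. Write $\lambda=\lambda(p)$, $z=(1+\lambda)e_d$, and
$$M_\infty=A(z)DT_\infty=\alpha(1+\lambda)^{\alpha-2}\operatorname{diag}\big(1,\dots,1,(1-\alpha)\lambda\big).$$
For a small fixed $\ve$, use the variables
$$\xi=\ve^{-1}M_\infty^{1/2}(x-e_d),\qquad \eta=\ve^{-1}M_\infty^{-1/2}A(z)(y+\lambda e_d).$$
In these variables $T_\infty$ is the identity. The cost $\tilde c=-\ve^{-2}\Phi_z(x-e_d,y+\lambda e_d)$ has the same optimal plans as $c(x-y)$, and it equals $-\xi\cdot\eta+O(\ve)$ in $C^3(B_3\times B_3)$. After multiplication by a common constant, the two densities are $1+O(\ve)+o(1)$ in $C^1(B_3)$ as $k\to\infty$.

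Restrict the rescaled plan $\gamma_O$ to $\{|\eta|\le1\}$. The restriction is optimal. Its first marginal is the source density restricted to the closed set $F$ of the partners of $\overline B_1$. By Proposition \ref{reflection}, for large $k$ we have $B_{1/2}\subset F\subset B_2$, and $|\xi-\eta|\le\delta_0$ on the support. So Theorem \ref{eps} applies. On a ball around $e_d$ which does not depend on the sequence, the plans are induced by maps $T_k$ which are bounded in $C^{1,1/2}$. Hence $T_k\to T_\infty$ in $C^1$.

Since $\nabla u_k=\nabla c(x-T_k)$, the functions $u_k$ are bounded in $C^{2,1/2}$ on this ball, and partners are unique there. Differentiation gives $A-D^2u_k=A\,DT_k$, which tends to $x_d^{\alpha-2}M_\infty$. Almost every target has only one partner, so the change of variables formula gives \eqref{jac}, that is,
$$\det(A-D^2u_k)=|\det A|\,\frac{(\sigma_k)_+(x)}{(\sigma_k)_-(T_k(x))}.$$
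Here $A$ and $T_k$ are smooth functions of $x$ and $\nabla u_k$, and the equation is uniformly elliptic at $u_k$. Schauder estimates bound all derivatives on a smaller ball, where therefore $T_k\to T_\infty$ in $C^\infty$. The sequence was arbitrary, and scaling back gives the statement.
\end{proof}

\subsection{The tangential derivatives of the potential}

Put $\dv_\pm W=\sigma_\pm^{-1}\dv(\sigma_\pm W)$. The linearization of \eqref{jac} is, up to sign,
$$L\varphi=\dv_+(M^{-1}\nabla\varphi).$$
Its principal part is $t^{2-\alpha}$ times a uniformly elliptic one, and its first order coefficients are $O_*(t^{1-\alpha})$.

\begin{lemma}\label{lin}
Let $w=\partial_iu$ with $1\le i\le d-1$, and let $\psi=e_d\cdot\nabla u$. If $B$ is small, then $\psi$ is positive and comparable with both $|\nabla u|$ and $t^{\alpha-1}$, and
$$Lw=O_*(1),\qquad L\psi\le C,\qquad L(t^\alpha)\ge1/C\qquad\text{in }D.$$
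\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{whitney}. Let $W$ be a smooth vector field near $p$. From $M^{-1}D^2u=(DT)^{-1}-I$ we get
$$M^{-1}\nabla(W\cdot\nabla u)=(DT)^{-1}(W\circ T)-W+\mathcal R,$$
where
$$\mathcal R=(DT)^{-1}(W-W\circ T)+M^{-1}(DW)^\top\nabla u=O_*(t).$$
By \eqref{jac}, $T$ carries one weighted divergence to the other, that is, $\dv_+((DT)^{-1}W\circ T)=(\dv_-W)\circ T$. Also, $\dv_\pm W$ equals $m\,W\cdot n/t$ plus a smooth function. Hence
$$L(W\cdot\nabla u)=m\,\frac{W\cdot n}t\circ T-m\,\frac{W\cdot n}t+O_*(1).$$
For $W=\partial_i$ the first two terms vanish. For $W=e_d$ both are nonpositive, since $t\circ T<0$. Finally,
$$L(t^\alpha)=\alpha\dv_+(tNn)=\alpha(m+1)Nn\cdot n+o(1)\qquad\text{as }x\to p.\qedhere$$
\end{proof}

So far we only know that $w=o(t^{\alpha-1})$. The function $\psi$ blows up faster than this, and it will serve as a barrier in place of a boundary condition on $\Sigma$.

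\begin{prop}\label{tangential}
There is $0<\theta\le\min(\alpha,1-\alpha)$ such that, in a smaller ball, $w=\partial_iu$ is bounded and $\nabla w=O_*(t^{\theta-1})$. In particular $w$ is $C^{0,\theta}$ up to $\Sigma$, and $u|_\Sigma$ is $C^{1,\theta}$.
\end{prop}

\begin{proof}
\emph{Step 1: boundedness.} We may assume that the previous estimates hold in a ball slightly larger than $B=B_{r_0}(p)$. Fix $\hat x\in D\cap B_{r_0/2}(p)$ and let $\zeta=|x-\hat x|^2$. Since $|L\zeta|\le Ct^{1-\alpha}$ and $|M^{-1}\nabla\psi|\le C$,
$$L(\zeta\psi)=\zeta L\psi+\psi L\zeta+2M^{-1}\nabla\psi\cdot\nabla\zeta\le C.$$
Choose $K_1$ so that $|w|\le K_1\zeta\psi$ on $\partial B\cap\{t>0\}$. By Lemma \ref{lin} we can then choose $K_2$ so that, for all $\ve\in(0,1)$, the function
$$\Theta=\pm w-\ve\psi-K_1\zeta\psi+K_2t^\alpha$$
satisfies $L\Theta>0$. Thus $\Theta$ has no interior maximum.

The vector $\nabla u$ is parallel to $x-T(x)$. So Theorem \ref{first} shows that $w/\psi\to0$, and hence $\Theta\to-\infty$, at every point of $\Sigma\cap\overline B$. On the rest of $\partial D$ we have $\Theta\le K_2r_0^\alpha$. Evaluating at $\hat x$ and letting $\ve\to0$, we obtain $|w(\hat x)|\le K_2r_0^\alpha$.

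\smallskip
\emph{Step 2: decay of the oscillation.} For a point $(\bar x',0)$ near $p$, let $Q_r=\{|x'-\bar x'|<r,\ 0<t<r\}$. We claim that there are $\delta,\delta'\in(0,\frac12)$ such that, for small $r$,
\begin{equation}\label{osc}
\osc_{Q_{\delta r}}w\le(1-\delta')\osc_{Q_{4r}}w+Cr^\alpha.
\end{equation}
On the flat cylinder $Z=\{|x'-\bar x'|<2r,\ 0<t<\delta r\}$ consider
$$\varphi=1+\Big(\frac t{\delta r}\Big)^\alpha-\frac{|x'-\bar x'|^2}{r^2}.$$
We have $L\varphi\ge(\delta r)^{-\alpha}/C-Cr^{-\alpha}$, and we fix $\delta$ so that $L\varphi\ge0$. Note that $\varphi\le2$, that $\varphi<0$ on the lateral side of $Z$, and that $\varphi\ge\frac12$ in $Q_{\delta r}$.

One of the functions $w-\inf_{Q_{4r}}w$ and $\sup_{Q_{4r}}w-w$ is at least $\frac12\osc_{Q_{4r}}w$ at $(\bar x',\delta r)$. Call it $g$. After rescaling lengths by $r$, the operator $r^\alpha L$ is uniformly elliptic, with bounded smooth coefficients, in $Q_{4r}\cap\{t>\delta r/2\}$. By the Harnack inequality, the minimum $g_0\geq 0$ of $g$ on the top of $Z$ satisfies
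$$g_0\ge\frac1C\osc_{Q_{4r}}w-Cr^\alpha.$$
For a large constant $K$ and $\ve\in(0,1)$, the function
$$g-\tfrac12g_0\varphi+\ve\psi+K\big((\delta r)^\alpha-t^\alpha\big)$$
is a strict supersolution of $L$ in $Z$. It is nonnegative on the top and on the side, and it tends to $+\infty$ on $\Sigma$. So it is nonnegative. Letting $\ve\to0$ gives $g\ge g_0/4-Kr^\alpha$ in $Q_{\delta r}$, which proves \eqref{osc}.

By iteration, $\osc_{Q_r}w\le Cr^\theta$ for some $\theta>0$, which we may take as small as we like. Now apply Schauder estimates to $w$ minus a constant, in balls of radius comparable with $t$. Since $Lw=O_*(1)$ and $\theta\le\alpha$, they give $\nabla w=O_*(t^{\theta-1})$. This implies that $w$ is H\"older continuous up to $\Sigma$. As $t\to0$, both $u(\cdot,t)$ and its derivatives in $x'$ converge uniformly, and the last claim follows.
\end{proof}

\subsection{The normal direction and the end of the proof}

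\begin{proof}[Proof of the Main Theorem]
Put $\beta=2-\alpha+\theta$, so that $\beta\le\min(2,3-2\alpha)$. Define $\rho>0$ and $P\perp n$ by
$$\nabla u=\alpha\rho^{\alpha-1}n+P,$$
and set $s=\rho-t$ and $E=\alpha^{-1}\rho^{2-\alpha}P$. By Proposition \ref{whitney}, both $\rho$ and $s$ are $O_*(t)$ and comparable with $t$. By Proposition \ref{tangential}, $P$ is bounded, $\nabla P=O_*(t^{\theta-1})$, and
$$\partial_i(\alpha\rho^{\alpha-1})=\partial_t\partial_iu=O_*(t^{\theta-1})\qquad(i<d).$$
Therefore
\begin{equation}\label{tang}
E=O_*(t^{2-\alpha}),\qquad \partial_i\rho=O_*(t^{\beta-1}),\qquad \partial_iE=O_*(t^{\beta-1}).
\end{equation}
The vector $z=x-T(x)$ satisfies $\nabla u=\alpha|z|^{\alpha-2}z$. Since $P\perp n$, we get $|z|=\rho\,(1+O_*(t^{2-2\alpha}))$, and then
\begin{equation}\label{T}
T(x)=x-\rho\,n-E+O_*(t^\beta).
\end{equation}

It remains to determine $\rho$. By \eqref{tang} and \eqref{T}, $\partial_iT=\partial_ix+O_*(t^{\beta-1})$ for $i<d$. Since $n\cdot E=0$ and $\partial_tn=0$, we also have $n\cdot\partial_tT=-\partial_ts+O_*(t^{\beta-1})$. As $\det DT<0$, it follows that
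$$|\det DT|=\partial_ts+O_*(t^{\beta-1}).$$
Moreover $|t(T(x))|=s+O_*(t^\beta)$ and $a(x)/b(T(x))=\lambda^{m+1}+O_*(t)$. So \eqref{jac} becomes
$$s^m\partial_ts=\lambda^{m+1}t^m+O_*(t^{m+\beta-1}).$$
Together with \eqref{tang}, this shows that the full gradient of $s^{m+1}-(\lambda t)^{m+1}$ is $O_*(t^{m+\beta-1})$. The function itself tends to $0$ on $\Sigma$, so it is $O_*(t^{m+\beta})$. Hence $s=\lambda t+O_*(t^\beta)$ and
$$T(x)=x-(1+\lambda)t\,n-E+O_*(t^\beta).$$
Since $P(\bar x+tn)=\nabla_\Sigma u(\bar x)+O(t^\theta)$, this is the expansion in (b).

In particular $T$ is a smooth map plus a term $O_*(t^{2-\alpha})$. Such a term is $C^{1,1-\alpha}$ up to $\Sigma$. Indeed, to compare its gradients at $x$ and $\tilde x$, use the bound on the second derivatives if $|x-\tilde x|\le t(x)/2$, and the bound on the first derivatives otherwise. By Theorem \ref{first}, each point of $\Sigma$ is its own only partner.

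Exchanging $\mu$ and $\nu$ gives the map $S$. Both maps describe the same set $\Gamma$, so they are inverse to each other near $p$. This proves (a). The optimality of the exponent is Proposition \ref{sharp} below.
\end{proof}

Combining this with the partial regularity argument of \cite{DF}, we obtain a global statement.

\begin{cor}\label{global}
In the Main Theorem, suppose also that $\sigma$ is concentrated on $\Omega$. Then the optimal map is smooth in $\{\tau>0\}$ outside a relatively closed null set, whose closure does not meet $\Sigma$.
\end{cor}

\begin{proof}
On $\{\tau>0\}$ the function $u$ is the minimum of $u(y)+c(\cdot-y)$ over $y\in\spt\sigma_-$, so it is locally semiconcave. By Alexandrov's theorem, a paraboloid touches it from below at almost every $x$. For almost every $x$, the partner lies in $\{\tau<0\}$. At such a pair, the proof of Lemma \ref{good} applies to $u,\Gamma,\sigma_\pm$, with \eqref{hall} in place of \eqref{hall2}; no condition on $\sup u$ or $\inf u$ is needed, because $\Gamma$ is compact. It shows that, along a sequence of scales, the rescaled pairs converge to the graph of $A^{-1}M$. As in Proposition \ref{whitney}, Theorem \ref{eps} gives smoothness near $x$. The last assertion is the Main Theorem.
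\end{proof}

\section{Appendix}

\subsection{The exponent cannot be improved}

By the expansion in (b), the map $T$ is not $C^{1,\alpha'}$ for any $\alpha'>1-\alpha$ near a point of $\Sigma$ where $\nabla_\Sigma u\ne0$. Such points must occur as soon as enough mass has to travel along the interface.

\begin{prop}\label{sharp}
Let $\Omega=(-R,R)\times(-1,1)^{d-1}$, $\tau=x_d+x_1/(2R)$ and $a=b=1$. Let $\sigma$ be given by \eqref{H} in $\Omega$ and vanish outside, and let $\mu=\sigma_+$, $\nu=\sigma_-$. If $R$ is large, then $\nabla_\Sigma u\ne0$ at some point of $\Sigma$.
\end{prop}

\begin{proof}
The density is odd, so the two masses agree. Suppose that $\nabla_\Sigma u\equiv0$. Since $\Sigma$ is connected, we may assume $u=0$ on $\Sigma$. Every point of $\Omega$ is within distance $3/2$ of $\Sigma$, so $|u|\le3/2$ in $\Omega$. Hence no mass moves farther than $3^{1/\alpha}$, and the mass which crosses $\{x_1=0\}$ is bounded independently of $R$. But this mass is at least $\sigma(\{x_1>0\})$, which is a positive constant times $R$.
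\end{proof}

For $m=1$ the density of $\sigma$ in this example is a linear function. So the loss of regularity is caused by the cost and not by the data.

\subsection{The sign of the Ma--Trudinger--Wang tensor}\label{sec:mtw}

Concave powers are sometimes listed among the costs satisfying the condition of \cite{MTW}, for instance in the introduction of \cite{PPS}. The sign of the cost matters here. Regard $A(z)$ as a function of $q=\nabla c(z)$. For a cost which is minimized, even the weak form of the condition requires $q\mapsto A\xi\cdot\xi$ to be concave along every line orthogonal to $\xi$. For $q\perp\xi$ we have
$$A\xi\cdot\xi=\alpha\,\big(|q|/\alpha\big)^{\frac{2-\alpha}{1-\alpha}}\,|\xi|^2,$$
which is strictly convex along the ray through $q$. Thus the condition fails at every pair of distinct points, and in particular at every pair $(x,T(x))$ with $x\notin\Sigma$ in the Main Theorem.

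\begin{thebibliography}{99}

\bibitem{BN} H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method, \emph{Bol. Soc. Brasil. Mat.} 22 (1991), 1--37.

\bibitem{Bre} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem{Caf1} L. A. Caffarelli, The regularity of mappings with a convex potential, \emph{J. Amer. Math. Soc.} 5 (1992), 99--104.

\bibitem{Caf2} L. A. Caffarelli, Boundary regularity of maps with convex potentials II, \emph{Ann. of Math.} 144 (1996), 453--496.

\bibitem{CF} S. Chen and A. Figalli, Boundary $\varepsilon$-regularity in optimal transportation, \emph{Adv. Math.} 273 (2015), 540--567.

\bibitem{CLLLW} S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, Hausdorff dimension of the singular set in optimal transport, arXiv:2610.28228.

\bibitem{CFT} T. C. Collins, B. Firester and F. Tong, Optimal regularity of optimal transport and degenerations of convex cones, arXiv:2609.37847.

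\bibitem{DF} G. De Philippis and A. Figalli, Partial regularity for optimal transport maps, \emph{Publ. Math. IH\'ES} 121 (2015), 81--112.

\bibitem{Fig} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, EMS, 2017.

\bibitem{GM} W. Gangbo and R. J. McCann, The geometry of optimal transportation, \emph{Acta Math.} 177 (1996), 113--161.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GK} M. Goldman and L. Koch, Partial regularity for optimal transport with $p$-cost away from fixed points, preprint, 2024.

\bibitem{HW} Y. Hong and F. Wang, Boundary $C^{2,\gamma}$ regularity for optimal transport potentials under the A3s MTW condition, arXiv:2611.24027.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990), 26--78.

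\bibitem{JS} Y. Jhaveri and O. Savin, On the regularity of optimal transports between degenerate densities, \emph{Arch. Ration. Mech. Anal.} 245 (2022), 819--861.

\bibitem{Kan} Y. Kanoria, The generalized excursion coupling as the limit of concave optimal transport, arXiv:2609.13587.

\bibitem{Loe} G. Loeper, On the regularity of solutions of optimal transportation problems, \emph{Acta Math.} 202 (2009), 241--283.

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, Regularity of potential functions of the optimal transportation problem, \emph{Arch. Ration. Mech. Anal.} 177 (2005), 151--183.

\bibitem{McC} R. J. McCann, Exact solutions to the transportation problem on the line, \emph{Proc. R. Soc. Lond. A} 455 (1999), 1341--1380.

\bibitem{OPR} F. Otto, M. Prod'homme and T. Ried, Variational approach to regularity of optimal transport maps: general cost functions, \emph{Ann. PDE} 7 (2021), article 17.

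\bibitem{PPS} P. Pegon, D. Piazzoli and F. Santambrogio, Full characterization of optimal transport plans for concave costs, \emph{Discrete Contin. Dyn. Syst.} 35 (2015), 6113--6132.

\bibitem{Vil} C. Villani, \emph{Topics in Optimal Transportation}, AMS, 2003.

\end{thebibliography}
\end{document}
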